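\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\cut}{cut}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{{\mathsf T}}

\title{Combinatorial generation via local detours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a purely local criterion for the existence of Gray codes.
A connected regular graph of sufficiently large degree has a Hamilton cycle, provided that the neighborhoods of any two adjacent vertices can be joined by a well-spread random path of bounded odd length.
No recursive structure, symmetry or expansion is required, and the degree does not have to grow with the number of vertices.
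The graph is even Hamilton-connected, or Hamilton-laceable if it is bipartite.

Our first application concerns Barnette's conjecture that all simple polytopes of dimension at least four are Hamiltonian.
We prove it in high dimensions for all simple polytopes with bounded 3-faces whose dual has no missing face of nearly full size, in particular for all flag simple polytopes with bounded 3-faces.
Our second application concerns geometric flip graphs.
We prove the conjectured existence of a cyclic Gray code for pseudo-triangulations for every sufficiently large planar point set in general position, and we obtain such codes for pointed pseudo-triangulations and for multitriangulations.
\end{abstract}

\maketitle

\section{Introduction}

Many families of combinatorial objects come with a natural local change, such as a transposition in a permutation or an edge flip in a triangulation.
These changes define a \emph{flip graph}, and a (cyclic) \emph{Gray code} is a Hamilton path (cycle) in this graph.
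A large number of flip graphs are known to be Hamiltonian~\cite{Mut23}, usually by a recursion designed for the objects at hand.
The zigzag framework of Hartung, Hoang, M\"utze and Williams~\cite{HHMW} unifies many of these recursions.
It applies when the flip graph arises from a smaller one by suitably replacing each vertex by a path.
For other families, such as the pseudo-triangulations of an arbitrary point set, no recursion of this kind is known.

One would therefore like a reason for the Hamiltonicity of flip graphs that does not depend on how the objects are built.
Many flip graphs are graphs of simple polytopes, and for these such a reason was proposed long ago.
Barnette conjectured that all simple 4-polytopes are Hamiltonian~\cite{Gru}, and the conjecture is open for simple polytopes of every dimension $d\ge4$; see~\cite[Conjecture~1.11]{PV}.

\subsection{Overview of our results}

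Our main result, Theorem~\ref{thm:main}, derives Hamiltonicity of a connected $d$-regular graph from a condition on balls of bounded radius.
For every edge $uv$ we ask for a random path of bounded odd length from a uniform neighbor of~$u$ to a uniform neighbor of~$v$, which we call a \emph{detour}.
If no vertex or edge is used too often by the detours and $d$ exceeds a constant, then there is a Hamilton path between any two vertices for which parity allows one.
The bound on how often a detour may use an edge has the best possible exponent (Section~\ref{sec:limits}).

The first application is to Barnette's conjecture.
For every $M$ and all sufficiently large~$d$, a simple $d$-polytope is Hamiltonian if its 3-faces have at most $M$ vertices and the missing faces of its dual have at most $(1-1/M)d$ vertices (Theorem~\ref{thm:sphere}).
The second condition is mild: a missing face never has more than $d$ vertices, except in a simplex, and for flag polytopes it has two.
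The result also holds for non-polytopal spheres.

The second application is to Gray codes for geometric objects.
A conjecture recorded in~\cite[Section~8]{Mut23} states that the pseudo-triangulations of a planar point set can be listed cyclically by removing, inserting or exchanging one edge in each step.
We prove this for all sufficiently large point sets in general position, together with the analogous statement for pointed pseudo-triangulations (Theorem~\ref{thm:pseudo}).
We also obtain cyclic Gray codes for the $k$-triangulations of a convex $n$-gon, for all but finitely many pairs $(n,k)$ (Theorem~\ref{thm:multi}).

\subsection{Related work}

The zigzag method gives Hamilton paths on quotientopes~\cite{HM}, and Hamilton cycles for supersolvable hyperplane arrangements~\cite{BCMMM,KSSW} and 2-associahedra~\cite{BHP}.
Other inductions treat $0/1$-polytopes~\cite{NP}, reflection groups~\cite{CSW} and graph associahedra~\cite{MP}.
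Barnette's other conjecture, on bipartite simple 3-polytopes, was proved recently~\cite{OAI} by an argument specific to the plane.

General criteria for sparse graphs rely on global expansion.
Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} proved that sufficiently strong expanders are Hamiltonian.
Brada\v{c} and Janzer~\cite{BJ} allow much weaker expansion for regular $n$-vertex graphs that are bipartite or far from bipartite, but they need the degree to be at least a large power of $\log n$.
Flag polytopes and flip graphs of pseudo-triangulations have degree $O(\log n)$, and the graphs covered by Theorem~\ref{thm:main} can have arbitrarily poor expansion.

Several ideas in our proof come from earlier work.
Merging the cycles of a cycle factor along short alternating cycles is the strategy behind the middle levels theorem~\cite{Mut16}.
Our switches are similar to the comparators of the sorting network method~\cite{HMMP}.
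Completing a thin spanning tree by a flow is due to Asadpour, Goemans, M\k{a}dry, Oveis Gharan and Saberi~\cite{AGMOS}.
We find the tree by combining Anari and Oveis Gharan's extension~\cite{AO} of the Marcus--Spielman--Srivastava theorem~\cite{MSS} with a theorem of Aharoni and Berger~\cite{AB}.
Couplings of adjacent neighborhoods also underlie Ollivier's curvature~\cite{Oll}.

\subsection{Outline of this paper}

Section~\ref{sec:detours} states the criterion and collects the tools.
The proof occupies Sections~\ref{sec:skeleton} and~\ref{sec:complete}.
Sections~\ref{sec:poly} and~\ref{sec:geo} contain the applications and use only the statement of Theorem~\ref{thm:main}.
Section~\ref{sec:limits} discusses limitations.

\section{Hamilton paths from detours}
\label{sec:detours}

\subsection{Preliminaries}

Graphs are finite and simple, unless we call them multigraphs.
We write $N(v)$ for the neighborhood of~$v$.
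An \emph{arc} $uv$ is an ordered pair of adjacent vertices.
Unless stated otherwise, sums over $e$ or~$f$ range over all arcs.
A walk \emph{uses} an arc if it traverses the underlying edge in either direction.
For symmetric matrices, $X\preceq Y$ means that $Y-X$ is positive semidefinite.

\subsection{Detour systems}

Let $G$ be a $d$-regular graph and $L\ge2$ an integer.
An \emph{$L$-detour system} assigns to every arc $e=uv$ a random path $W_e=x_0x_1\cdots x_k$ in~$G$ of odd length $k\le L$ with the following properties, where $m_e(f)$ denotes the probability that $W_e$ uses~$f$.
\begin{enumerate}[label=(D\arabic*)]
\item The vertex $x_0$ is uniformly distributed in $N(u)$, and $x_k$ is uniformly distributed in $N(v)$.
\item We have $\Pr(x\in W_e)\le L/d$ for every vertex~$x$, and $m_e(f)\le d^{-1-1/L}$ for every arc~$f$.
\item We have $\sum_e m_e(f)\le L$ for every arc~$f$.
\end{enumerate}
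The two ends of $W_e$ need not be independent.
In the hypercube, for example, a typical detour starts at~$u$ with a random bit~$i$ flipped.
It then flips a second random bit, then the bit in which $u$ and~$v$ differ, and finally bit~$i$.

\begin{theorem}
\label{thm:main}
For every $L$ there is a $d_0$ such that the following holds.
Let $G$ be a connected $d$-regular graph with $d\ge d_0$ that has an $L$-detour system.
Then any two distinct vertices $s,t$ that are joined by a walk of odd length are the ends of a Hamilton path.
In particular, $G$ has a Hamilton cycle.
\end{theorem}

The proof has two parts.
We first construct a sparse \emph{skeleton}, consisting of one long cycle and many short paths, each of which can be merged with the long cycle by a local switch.
We then extend the skeleton to a cycle factor in which every cycle meets the skeleton.
Without expansion, the skeleton could unbalance a cut so badly that no extension exists.
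The main task is to prevent this for all cuts at once.

Until the end of Section~\ref{sec:complete} we fix $G$, the detours, and $s,t$.
We put
\[
\eps:=1/2000,\qquad \beta:=\eps/(4L),\qquad \ell:=12L+4,\qquad r:=800\ell^2 .
\]
We choose $K$ large in terms of~$L$, and then $d$ large in terms of $K$ and~$L$.
The notation $o(\cdot)$ refers to $d\to\infty$ with $K,L$ fixed.
The constants in $O(\cdot)$ depend only on~$L$, except in Section~\ref{sec:complete} and in failure probabilities, where they may also depend on~$K$.

\subsection{The double cover}

Let $\Gamma$ be the bipartite graph with two \emph{nodes} $v^+,v^-$ for every vertex~$v$ of~$G$, and an edge $u^+v^-$ for every arc~$uv$.
We identify the edges of~$\Gamma$ with the arcs of~$G$, and we put $\sigma(v^\pm):=\pm1$.
For a function $g$ on the nodes, let $\nabla g(uv):=g(u^+)-g(v^-)$, and let $Pg(p)$ be the average of~$g$ over the neighbors of the node~$p$.
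If $g$ takes values in $\{0,1\}$, then an edge $e$ is \emph{cut} if $\nabla g(e)\ne0$, and $\cut(g)$ is the number of cut edges.
In this case, $d\,|g(p)-Pg(p)|$ is the number of cut edges at~$p$.

As $W_{uv}$ has odd length, it lifts to a path $x_0^-x_1^+\cdots x_k^+$ in~$\Gamma$ from a uniform neighbor of~$u^+$ to a uniform neighbor of~$v^-$.
Let $w_e(f)$ be the probability that the lift of $W_e$ traverses $f$ from its positive to its negative end, minus the probability that it does so in the other direction.
Telescoping along the lift gives
\begin{equation}
\label{eq:tele}
\nabla Pg(e)=\langle w_e,\nabla g\rangle .
\end{equation}
We have $|w_e(f)|\le m_e(f)$ and $\sum_f|w_e(f)|\le L$.
By the Cauchy--Schwarz inequality, every vector $\varphi$ indexed by the arcs therefore satisfies
\begin{equation}
\label{eq:cs}
\langle w_e,\varphi\rangle^2\le L\sum_f m_e(f)\varphi(f)^2\le Ld^{-1-1/L}\|\varphi\|^2 .
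\end{equation}

\subsection{Sparse sets}

A set $U\subseteq V(G)$ is \emph{$\delta$-sparse} if every detour meets~$U$ with probability at most~$\delta$, and
\[
\sum_{e\text{ incident with }U}m_e(f)\le\delta\qquad\text{for every arc }f.
\]
By~(D1), every vertex then has at most $\delta d$ neighbors in~$U$.
A set of nodes of $\Gamma$ is $\delta$-sparse if the set of underlying vertices is.
The next lemma says that deleting a sparse set hardly affects the cuts of~$\Gamma$.

\begin{lemma}
\label{lem:extend}
Let $U$ be a $\delta$-sparse set of nodes with $\delta\le1/40$, and let $g\colon V(\Gamma)\setminus U\to\{0,1\}$ cut $c$ edges of $\Gamma-U$.
Then $g$ has a $\{0,1\}$-valued extension to $V(\Gamma)$ that cuts at most $150\delta c$ edges incident with~$U$.
\end{lemma}

\begin{proof}
For a node $p$, let $q(p)$ be the fraction of its $d$ neighbors that lie outside~$U$ and have value~1.
For an edge $e=pp'$, let $b(e)$ be the probability that the lift of $W_e$ contains a cut edge of $\Gamma-U$.
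If the lift avoids both $U$ and these edges, then its ends have the same value.
Hence $|q(p)-q(p')|\le b(e)+\delta$.
For $p\in U$ we let $g(p)$ be an integer nearest to~$q(p)$.

Call a node outside $U$ \emph{rough} if it lies on at least $d/20$ cut edges of $\Gamma-U$.
There are at most $40c/d$ rough nodes, each with at most $\delta d$ neighbors in~$U$.
Call an edge $e$ incident with $U$ \emph{rough} if it has a rough end or $b(e)\ge1/10$.
By sparseness, the values $b(e)$ of the edges incident with $U$ sum to at most $\delta c$.
So there are at most $50\delta c$ rough edges.

If $p\in U$, $p'\notin U$ and the edge $pp'$ is not rough, then
\[
|q(p)-g(p')|\le(1/10+\delta)+(1/20+\delta)\le1/5,
\]
so $pp'$ is not cut.
Call $p\in U$ \emph{settled} if it lies on such an edge.
A non-rough edge between settled nodes is not cut either, as the two values of $q$ differ by at most $1/8$ and are within $1/5$ of an integer.
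Every unsettled node of $U$ has at least $d/2$ rough edges leaving~$U$.
Thus there are at most $100\delta c/d$ such nodes, and they lie on at most $100\delta c$ edges.
\end{proof}

\subsection{Local random experiments}
\label{sec:lll}

Twice we perform independent trials at the vertices of~$G$.
Each requirement on the outcome is determined by the trials within distance $O(1)$ of some vertex, and there are $d^{O(1)}$ requirements per vertex.
We call a requirement \emph{likely} if it fails with probability $\exp(-d^{\Omega(1)})$.
By the Lov\'asz local lemma, some outcome meets all likely requirements, regardless of the size of~$G$.

A random variable is likely to be within $o(1)$ of its mean in each of the following cases, by Chernoff's bound and by the bounded differences inequality, respectively; see~\cite{AS}.
\begin{enumerate}[label=(C\arabic*)]
\item It is a sum of independent terms in $[0,O(d^{-1/L})]$ and has mean $O(1)$.
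\item The trial at a vertex $x$ changes it by at most $c_x=O(d^{-1/L})$, where $\sum_xc_x=O(1)$.
\end{enumerate}
To show that $U$ is sparse, it suffices to bound the sums $\sum_{x\in U}\Pr(x\in W_e)$ and $\sum_{x\in U}\sum_{e\ni x}m_e(f)$.
In both sums, each vertex contributes $O(d^{-1/L})$, and all vertices of~$G$ together contribute at most~$2L$.
So (C1) has the following consequence.
\begin{enumerate}[label=(C3)]
\item Suppose that each trial puts $O(1)$ nearby vertices into~$U$, and that every vertex is put into $U$ at most $\theta\le1$ times in expectation. Then the requirements for $U$ to be $(2L\theta+o(1))$-sparse are likely.
\end{enumerate}

\subsection{Thin spanning trees}

We use the following two results.

\begin{theorem}[{\cite[Theorem~1.2]{AO}}]
\label{thm:ao}
Let $\mu$ be a homogeneous strongly Rayleigh distribution on the subsets of a finite set, in which every element has probability at most~$\eps_1$.
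Assign to each element $i$ a vector $u_i$ such that $\|u_i\|^2\le\eps_2$ and $\sum_iu_iu_i^\T\preceq I$.
Then some set $S$ in the support of $\mu$ satisfies $\|\sum_{i\in S}u_iu_i^\T\|\le4(\eps_1+\eps_2)+2(\eps_1+\eps_2)^2$.
\end{theorem}

In~\cite{AO} the sum is assumed to equal~$I$, which we can achieve by adding elements of probability zero.
We only need that choosing a uniform spanning tree in each component of a multigraph is a homogeneous strongly Rayleigh distribution~\cite{BBL}.
By Kirchhoff's formula, the probability of an edge is then the effective resistance between its ends.

\begin{theorem}[\cite{AB}]
\label{thm:ab}
If a matroid has $2\Delta$ pairwise disjoint bases, and $J$ is a graph of maximum degree at most~$\Delta$ on its ground set, then some basis is an independent set of~$J$.
\end{theorem}

This is a special case of the theorem of Aharoni and Berger that a simplicial complex $\mathcal C$ on the ground set $E$ contains a basis if $\eta(\mathcal C[S])\ge\operatorname{rk}(E)-\operatorname{rk}(E\setminus S)$ for all $S\subseteq E$, where $\eta$ is the topological connectivity plus two.
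Indeed, the disjoint bases bound the right-hand side by $|S|/(2\Delta)$, and the independence complex of $J$ satisfies $\eta(\mathcal C[S])\ge|S|/(2\Delta)$ by the total domination bound; see~\cite{AB,Mes}.

\begin{lemma}
\label{lem:tree}
Consider a connected multigraph whose edges $i$ have conductances $\kappa_i>0$, such that the effective resistance between the ends of any edge is at most~$1$.
Suppose that each edge $i$ carries a set $S_i$ of size at most~$\ell$ and a vector~$v_i$, and that for some $\lambda>0$,
\[
\sum_{i:\,x\in S_i}\kappa_i\le\frac1{40\ell^2}\ \text{ for all }x,\qquad
\|v_i\|^2\le\lambda\ \text{ for all }i,\qquad
\sum_i\kappa_iv_iv_i^\T\preceq\lambda I .
\]
Then there is a spanning tree $T$ such that the sets $S_i$, $i\in T$, are pairwise disjoint and $\sum_{i\in T}v_iv_i^\T\preceq800\ell^2\lambda I$.
\end{lemma}

\begin{proof}
Put $D:=40\ell^2$ and $u_i:=\big(v_i/\sqrt{D\lambda},\ \mathbf 1_{S_i}/\sqrt\ell\big)$.
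Then $\|u_i\|^2\le2$, and for all vectors $(\varphi,\psi)$,
\[
D\sum_i\kappa_i\langle u_i,(\varphi,\psi)\rangle^2\le2\|\varphi\|^2+2D\sum_i\kappa_i\sum_{x\in S_i}\psi(x)^2\le2\|\varphi\|^2+2\|\psi\|^2 .
\]
Choose $n\ge8$ so large that $\lceil n\kappa_i\rceil\le1.1n\kappa_i$ for all~$i$.
Replace each edge $i$ by $\lceil n\kappa_i\rceil$ parallel edges of unit conductance, each carrying the vector $u_i/\sqrt{2.2n}$, and take $D$ disjoint copies of this multigraph.
Theorem~\ref{thm:ao} applies with $\eps_1=\eps_2=1/n$.
It yields $D$ spanning trees such that the sum of $u_iu_i^\T$ over all their edges has norm at most $2.2n(8/n+8/n^2)\le20$.

Regard these trees as edge-disjoint trees on the original vertex set.
The first block of coordinates shows that the sum of $v_iv_i^\T$ over their edges is at most $20D\lambda I$.
The second block shows that every $x$ lies in $S_i$ for at most $20\ell$ of their edges.
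Joining two edges whenever their sets intersect thus defines a graph of maximum degree at most $20\ell^2=D/2$.
Now apply Theorem~\ref{thm:ab} to the graphic matroid of the union of the trees.
\end{proof}

\section{Building the skeleton}
\label{sec:skeleton}

We add an auxiliary arc $ts$ to~$G$.
It is not an edge of~$\Gamma$, but we still write $\nabla g(ts)=g(t^+)-g(s^-)$.

\begin{lemma}
\label{lem:skeleton}
There is a vertex-disjoint union $R$ of one directed cycle and some nontrivial directed paths in $G+ts$ that contains the arc~$ts$ and has the following properties.
Here $A$ and $B$ are the sets of first and last vertices of the paths, and $X:=\{u^+,v^-\mid uv\in R\}$.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item The set $V(R)$ is $\eps$-sparse.
\item Every vertex of $G$ has between $d/(2K)$ and $2d/K$ neighbors in~$A$, and likewise in~$B$.
\item Every $g\colon V(\Gamma)\to\{0,1\}$ satisfies
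\[
\Big|\sum_{e\in R}\nabla g(e)\Big|\le2\sum_{p\in X}|g(p)-Pg(p)|+\frac{\eps}{d}\cut(g).
\]
\item If $R$ extends to a spanning union of disjoint directed cycles, each of which contains an arc of~$R$, then $G$ has a Hamilton path from $s$ to~$t$.
\end{enumerate}
\end{lemma}

The remainder of this section proves this lemma.

\subsection{Connectors and hubs}

Let $\omega=v_0\cdots v_k$ be a walk in $G$ with $1\le k=O(1)$.
Choose $x_0\in N(v_0)$ uniformly.
For $j=1,\ldots,k$, follow the detour $W_{v_{j-1}v_j}$ conditioned to start at $x_{j-1}$, and call its end~$x_j$.
By~(D1), every $x_j$ is uniform in $N(v_j)$, so the $j$th part is distributed as $W_{v_{j-1}v_j}$.
We call the resulting walk the \emph{shadow} of~$\omega$.
It has at most $kL+1$ vertices, it contains a given vertex with probability $O(1/d)$, and it uses a given arc $f$ with probability at most $\sum_{e\in\omega}m_e(f)$.

Suppose that $v_0\ne v_k$ and that the shadow avoids both vertices.
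We then shorten it to a possibly trivial path from $x_0$ to~$x_k$, and we add the edges $v_0x_0$ and~$x_kv_k$.
This gives a path from $v_0$ to $v_k$, which we call a \emph{connector along~$\omega$}.

For every vertex $a$ we define a random subgraph $H_a$ with $O(1)$ vertices, the \emph{hub with root~$a$}.
Each of the following choices is conditioned on avoiding the vertices already present, an event of probability $1-O(1/d)$.
\begin{enumerate}[label=(\arabic*)]
\item Choose uniform neighbors $b,a_1,\ldots,a_r,o$ of~$a$, in this order. Choose a uniform neighbor $b_j$ of each~$a_j$ and a uniform neighbor $o'$ of~$o$. Add the corresponding edges.
\item Add two connectors along the edge~$oo'$. Two of the three paths between $o$ and $o'$ have the same parity, so they form an even cycle $c_0c_1\cdots c_{k-1}c_kc_{1-k}\cdots c_{-1}$ with $k\ge2$.
\item Add connectors from $c_j$ to $c_{-j}$ for $1\le j\le k-2$, which we call \emph{chords}. Also add connectors from $a$ to~$c_0$, from $c_{k-1}$ to~$b$, from $c_{1-k}$ to~$a_1$, from $b_j$ to $a_{j+1}$ for $1\le j<r$, and from $b_r$ to~$c_k$. All of them are taken along shortest paths in the graph built in steps (1) and~(2).
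\end{enumerate}

Let $M_0$ be the perfect matching of the even cycle that contains $c_kc_{1-k}$, and let $M_1$ be the other one.
The chords and $M_0$ form the edge $c_kc_{1-k}$ and a path from $c_0$ to $c_{k-1}$ through all chords.
Similarly, the chords and $M_1$ form the edge $c_kc_{k-1}$ and a path from $c_0$ to~$c_{1-k}$.

Consequently, $M_0$ and the connectors of step~(3) form a path from $a$ to~$b$, the \emph{hub path}, and a cycle disjoint from it, the \emph{hub cycle}.
We direct the path from $a$ to~$b$, and we direct the cycle so that it contains the arcs $a_jb_j$.
These $r$ arcs are the \emph{slots} of the hub.
If the hub path and the edge $c_kc_{1-k}$ lie on two disjoint cycles, then replacing $M_0$ by $M_1$ merges them into one undirected cycle on the same vertices.
We call this \emph{switching} the hub.

For every edge $f$ and every vertex $x$ we have
\begin{equation}
\label{eq:stat}
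\sum_a\Pr(f\in H_a)=O(1/d),\qquad \sum_a\Pr(x\in H_a)=O(1).
\end{equation}
Indeed, these bounds hold when the hub consists only of its root, and each of the $O(1)$ choices preserves them.
For an edge from an existing vertex to a uniform neighbor, the first bound follows from the second.
For the shadow of an existing path, it follows from $\sum_eO(1/d)\,m_e(f)=O(1/d)$.
The bound for the new vertices follows by summing over their $d$ edges.
Each conditioning costs a factor of at most~2.

\subsection{Choosing the hubs}

Independently for each vertex~$a$, we draw a hub $H_a$ with probability~$1/K$.
Let $Y$ consist of $s$, $t$ and the vertices of all drawn hubs.
We \emph{keep} a drawn hub if it avoids $s$, $t$ and all other drawn hubs.
Let $A_0$ and $B$ be the sets of vertices $a$ and $b$ of the kept hubs, respectively.
Independently of this, we put each vertex into a set $Z$ with probability~$\beta$.

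We claim that some outcome has the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item The set $Y$ is $O(1/K)$-sparse, and $Y\cup Z$ is $\eps$-sparse.
\item For every $f$, the sum of $m_e(f)$ over all arcs $e$ whose edge lies in a drawn hub is $O(1/(Kd))$.
\item Every vertex has between $2d/(3K)$ and $4d/(3K)$ neighbors in~$A_0$, and likewise in~$B$.
\item The shadow of every walk of length~6 lies in $Z$ with probability at least $\beta^{6L+1}/2$.
\end{enumerate}
By Section~\ref{sec:lll}, it suffices to check that each requirement is likely.
For~(S1) use (C3), \eqref{eq:stat} and $2L\beta=\eps/2$.
For~(S2), multiply the sum by~$d$ and use (C1), \eqref{eq:stat} and~(D3).
The probability in~(S4) is a function of $Z$ with mean at least $\beta^{6L+1}$.
A vertex $x$ changes it by at most the probability that the shadow contains~$x$, so (C2) applies.

For~(S3), fix a vertex $v$ and consider the drawn hubs with $a\in N(v)$, or those with $b\in N(v)$.
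In both cases their number has mean exactly $d/K$, and by (C1) it is likely to be $(1+o(1))d/K$.
Let $F$ count those among them that meet another drawn hub.
By~\eqref{eq:stat} we have $\E F=O(d/K^2)$, so the median of $F$ is at most $d/(8K)$.
One trial changes $F$ by $O(1)$, because a hub can be the only one that meets at most as many other hubs as it has vertices.
Moreover, $F\ge j$ is certified by $2j$ trials.
By Talagrand's inequality~\cite[Section~7.7]{AS}, it is likely that $F\le d/(4K)$.
At most two further hubs are lost because of $s$ and~$t$.
This proves the claim, and we fix such an outcome.

\subsection{Linking the hub cycles}

We define a multigraph on $A_0$ whose edges are ways to merge two hub cycles.
For an arc $uv$ of $G$, consider the following experiment.
Choose $a\in A_0\cap N(u)$ and $a'\in A_0\cap N(v)$ uniformly and independently.
If $a\ne a'$, choose uniform slots $a_jb_j$ and $a'_kb'_k$ of their hubs, and choose connectors along the two \emph{routes}
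\[
a_j,\,a,\,u,\,v,\,a',\,a'_k,\,b'_k\qquad\text{and}\qquad a'_k,\,a',\,v,\,u,\,a,\,a_j,\,b_j .
\]
Given the routes, we condition on the two shadows being disjoint and contained in $Z\setminus Y$.
By (S1) and (S4), and since $K$ is large, this event has probability bounded below in terms of~$L$ only.

Each outcome with $a\neq a'$ is called a \emph{link} between $a$ and~$a'$.
Its conductance is $5/(Kd)$ times its probability.
For a link~$i$, let $S_i$ consist of its two slots and the inner vertices of its two connectors, so that $|S_i|\le\ell$.
Direct the connectors like their routes, and let $v_i$ be the sum of the vectors $w_e$ over their at most $\ell$ arcs.
We verify the hypotheses of Lemma~\ref{lem:tree} for the multigraph of all links, with $\lambda=O(1/(Kd))$.

\subsubsection*{Resistances}

Let $\psi\colon A_0\to\mathbb R$, and let $\bar\psi(u)$ and $\operatorname{Var}(u)$ be the mean and variance of $\psi$ on $A_0\cap N(u)$.
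The energy of~$\psi$, which is the sum of $\kappa_i(\psi(a)-\psi(a'))^2$ over all links, equals $5\mathcal E/(Kd)$, where
\[
\mathcal E:=\sum_{\text{arcs }uv}\big(\bar\psi(u)-\bar\psi(v)\big)^2+2d\sum_u\operatorname{Var}(u).
\]
As $G$ is connected, $\mathcal E=0$ forces $\psi$ to be constant, so the multigraph is connected.

Let $\hat\psi(x)$ be the average of $\bar\psi$ over $N(x)$.
For $a\in A_0$, property~(S3) gives
\[
\big(\psi(a)-\hat\psi(a)\big)^2\le\frac1d\sum_{u\in N(a)}\big(\psi(a)-\bar\psi(u)\big)^2\le\frac1d\cdot\frac{2d}K\sum_u\operatorname{Var}(u)\le\frac{\mathcal E}{Kd}.
\]
Applying \eqref{eq:tele} and~\eqref{eq:cs} to $g(x^\pm):=\bar\psi(x)$ shows that $(\hat\psi(x)-\hat\psi(x'))^2=o(1/d)\,\mathcal E$ for adjacent $x,x'$.
The ends $a,a'$ of a link are joined by a walk of length~3, so
\[
|\psi(a)-\psi(a')|\le(2+o(1))\sqrt{\mathcal E/(Kd)}.
\]
Thus $(\psi(a)-\psi(a'))^2$ is at most the energy of $\psi$.
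Since $\psi$ was arbitrary, the effective resistance between $a$ and $a'$ is at most~1.

\subsubsection*{Loads}

The \emph{load} of an object is the total conductance of the links in which it occurs, counted with multiplicity.
A root $a$ can be chosen as the first root for $d^2$ arcs and as the second root for $d^2$ arcs, each time with probability at most $2K/d$.
So the links at $a$ have total conductance at most~20, and every slot has load at most $20/r=1/(40\ell^2)$.

Call a nonnegative weighting $\rho$ of the edges of $G$ \emph{light} if it is $O(1)$ on the edges of drawn hubs, $O(1/d)$ on the other edges incident with~$Y$, and $O(1/(Kd))$ elsewhere.
By (S2), (S1) and~(D3), a light weighting satisfies
\begin{equation}
\label{eq:light}
\sum_e\rho(e)m_e(f)=O(1/(Kd))\qquad\text{for all }f.
\end{equation}

The loads of the edges on the routes are light.
Indeed, they are $O(1/(Kd))$ for the middle edges~$uv$, they are $O(1/d)$ for the edges $au$ and~$va'$, and they are $O(1)$ for the hub edges.
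By~\eqref{eq:light}, and since the conditioning costs only a factor $O(1)$, every edge has load $O(1/(Kd))$ on the shadows.
Summing over the edges at a vertex, every vertex has load $O(1/K)\le1/(40\ell^2)$ on the shadows.
This proves the hypothesis on the sets~$S_i$.

The first and last edges of the connectors are incident with $Y$ and have load $O(1/d)$.
Hence the loads $\rho$ of the edges on the connectors are light as well.
By \eqref{eq:cs} and~\eqref{eq:light},
\[
\sum_i\kappa_i\langle v_i,\varphi\rangle^2\le\ell\sum_e\rho(e)\langle w_e,\varphi\rangle^2=O(1/(Kd))\,\|\varphi\|^2 .
\]
Finally, \eqref{eq:cs} gives $\|v_i\|^2\le\ell^2Ld^{-1-1/L}=o(1/d)$.

\subsection{Proof of Lemma~\ref{lem:skeleton}}

Let $T$ be the spanning tree given by Lemma~\ref{lem:tree}.
For each link in~$T$, delete its two slots from the hub cycles and insert its two connectors.
As the sets $S_i$ are disjoint and $T$ is a tree, this merges the cycles of all kept hubs into one directed cycle~$Q$.
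Choose a root $a^*\in A_0\cap N(s)$, and prepend the arcs $ts$ and $sa^*$ to its hub path.
Let $R$ consist of~$Q$, this extended path, and the paths of the other kept hubs.
Then $V(R)\subseteq Y\cup Z$ and $A=(A_0\setminus\{a^*\})\cup\{t\}$, so (R1) and (R2) follow from (S1) and~(S3).

In the situation of~(R4), every cycle other than $Q$ contains a hub path.
Switching one hub for each of these cycles merges them with~$Q$, one after the other.
We obtain a Hamilton cycle through the auxiliary arc~$ts$, which proves~(R4).

To prove~(R3), partition the arcs of $R$ into \emph{pieces}: the links of~$T$, the single arcs inherited from hubs, and the pair $\{ts,sa^*\}$.
For a piece~$i$, let $n_i$ and $\alpha_i$ be the sums of $\nabla g$ and of $\nabla Pg$ over its arcs, respectively.
Every node of $X$ belongs to exactly one arc of~$R$, so
\[
\sum_i|n_i-\alpha_i|\le\sum_{p\in X}|g(p)-Pg(p)|.
\]
As $n_i$ is an integer, distinguishing whether or not $|\alpha_i|\le|n_i|/2$ gives
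\[
|n_i|\le2|n_i-\alpha_i|+4\alpha_i^2 .
\]
For a link we have $\alpha_i=\langle v_i,\nabla g\rangle$ by~\eqref{eq:tele}.
So the sum of $\alpha_i^2$ over the links is $O(1/(Kd))\cut(g)$ by the choice of~$T$.
The same bound holds for the hub arcs, by \eqref{eq:cs} and~(S2).

For the last piece we use $|n_i|\le|n_i-\alpha_i|+|\alpha_i|$ instead.
Since $G$ has an odd walk from $t$ to~$s$, the nodes $t^+$ and $s^-$ are connected in~$\Gamma$.
Apply \eqref{eq:tele} to $sa^*$ and to the edges of a shortest path between these two nodes.
For any fixed~$f$, only $O(1)$ edges $e$ of a shortest path are close enough to $f$ in $\Gamma$ to have $w_e(f)\neq0$.
Hence $|\alpha_i|=O(d^{-1-1/L})\cut(g)$.
Adding these estimates proves~(R3) for large $K$ and~$d$.
\qed

\section{Completing the skeleton}
\label{sec:complete}

Fix $R,A,B,X$ as in Lemma~\ref{lem:skeleton}, and put $V_0:=V(G)\setminus V(R)$ and $\Gamma':=\Gamma-X$.
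The nodes of $\Gamma'$ are $u^+$ for $u\in V_0\cup B$ and $v^-$ for $v\in V_0\cup A$.
Every perfect matching of~$\Gamma'$ extends $R$ to a spanning union of directed cycles.
We need one that creates no cycle inside~$V_0$.
From now on, implicit constants may depend on both $K$ and~$L$.

\subsection{A fractional perfect matching}

\begin{lemma}
\label{lem:frac}
There are weights $y(e)\in[1/(2d),3/(2d)]$ on the edges of\/ $\Gamma'$ that sum to~$1$ at every node.
\end{lemma}

\begin{proof}
Direct all edges from their positive to their negative end, and write $y=1/d+\varphi$.
We need a flow $\varphi$ with $|\varphi|\le1/(2d)$ and net outflow $\sigma(p)(1-\deg_{\Gamma'}(p)/d)$ at every node~$p$.
By the max-flow min-cut theorem, it exists provided that every $g\colon V(\Gamma')\to\{0,1\}$ with $c$ cut edges in $\Gamma'$ satisfies $|\Sigma|\le c/(2d)$, where
\[
\Sigma:=\sum_{p\in V(\Gamma')}\sigma(p)g(p)-\frac1d\sum_{e\in\Gamma'}\nabla g(e).
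\]
Extend $g$ to $X$ by Lemma~\ref{lem:extend}.
We have $\sum_{p\in V(\Gamma)}\sigma(p)g(p)=\frac1d\sum_{e\in\Gamma}\nabla g(e)$ because $\Gamma$ is $d$-regular, and $\sum_{p\in X}\sigma(p)g(p)=\sum_{e\in R}\nabla g(e)$.
Therefore
\[
\Sigma=\frac1d\sum_{e\in\Gamma\text{ incident with }X}\nabla g(e)-\sum_{e\in R}\nabla g(e).
\]
At most $150\eps c$ cut edges are incident with~$X$, so $\sum_{p\in X}|g(p)-Pg(p)|\le300\eps c/d$ and $\cut(g)\le2c$.
Now (R3) gives $|\Sigma|\le(150+600+2)\eps c/d\le c/(2d)$.
\end{proof}

\subsection{Heights}

To exclude cycles inside~$V_0$, we give every vertex a height and allow only arcs that go up.
The next lemma shows that this restriction can be made almost invisible to the weights~$y$.

\begin{lemma}
\label{lem:heights}
There are constants $0<\gamma,\gamma'<1/2$, heights $h\colon V_0\to(0,1)$, and weights $z$ on the edges of\/ $\Gamma'$ with the following properties.
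Put $h:=0$ on $B$ and $h:=1$ on~$A$, and let $H$ be the spanning subgraph of\/ $\Gamma'$ formed by the arcs $uv$ with $h(u)<h(v)$.
Call $v\in V_0$ \emph{low} if $h(v)<\gamma$, and \emph{high} if $h(v)>1-\gamma$.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item We have $z=\Theta(1/d)$ on~$H$, and $z=0$ elsewhere.
\item The difference $\xi:=y-z$, extended by zero to~$\Gamma$, satisfies $\sum_{e\ni p}\xi(e)=o(1)$ for every node~$p$, and $\sum_e\xi(e)w_e(f)=o(1/d)$ for every arc~$f$.
\item The set consisting of $V(R)$ and all low and high vertices is $2\eps$-sparse.
\item For every arc $e$, with probability at least $\gamma'$ the vertices of $W_e$ are alternately high and low, starting with a high one.
\end{enumerate}
\end{lemma}

\begin{proof}
An \emph{excursion} is a directed walk $bv_1\cdots v_ka$ with $k\ge0$, $b\in B$, $a\in A$ and $v_1,\ldots,v_k\in V_0$.
Its weight is the product of $y$ over its arcs.
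We label its positions by $0<t_1<\cdots<t_k<1$, where the $t_j$ are $k$ independent uniform numbers from $(0,1)$ in increasing order.

Fix $v\in V_0$.
Run the Markov chain with transition probabilities $y$ forward from $v$ until it hits~$A$, and independently run the reversed chain from $v$ until it hits~$B$.
By~(R2), each step ends the run with probability at least $1/(4K)$.
This experiment produces every excursion with a marked occurrence of~$v$ with probability equal to its weight, and it satisfies $\E k^2=O(1)$ and $\Pr(k=1)=\Omega(1)$.
Let $\mu_v$ be the distribution of the label at the marked position.
Given~$k$, each $t_j$ has density at most~$k$, and for $k=1$ the density is~1.
So $\mu_v$ has density $\Theta(1)$ on $(0,1)$.
For $v\in B$ and $v\in A$, let $\mu_v$ be the point mass at $0$ and at~$1$, respectively.

In the same way, the excursions with a marked occurrence of an arc $uv$ of $\Gamma'$ have total weight $y(uv)$.
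After normalizing these weights, let $\mu_{uv}$ be the distribution of the pair of labels at the marked arc.
Again $\E k^2=O(1)$, and the smallest possible value of $k$ has probability~$\Omega(1)$.
Given $k$, the joint density of $(t_j,t_{j+1})$ is at most~$k^2$.
Hence $\mu_{uv}$ has a density $\theta_{uv}$ with respect to $\mu_u\times\mu_v$ that is $\Theta(1)$ on increasing pairs and zero elsewhere.
Grouping the marked excursions by the next arc, or by the previous arc, shows that
\begin{equation}
\label{eq:marg}
\mu_u=\sum_vy(uv)\,\mu_{uv}^{(1)}\quad(u\in V_0\cup B),\qquad
\mu_v=\sum_uy(uv)\,\mu_{uv}^{(2)}\quad(v\in V_0\cup A),
\end{equation}
where $\mu_{uv}^{(1)}$ and $\mu_{uv}^{(2)}$ are the two marginals of~$\mu_{uv}$.

Now choose the heights $h(v)$ independently according to~$\mu_v$, and put
\[
z(uv):=y(uv)\,\theta_{uv}(h(u),h(v)).
\]
Then (H1) holds and $\E z=y$.
We check that the other requirements are likely.

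Given the height of the vertex underlying a node~$p$, the sum of $z$ at $p$ consists of independent terms of size $O(1/d)$.
Its mean is~1 by~\eqref{eq:marg}, so (C1) gives the first part of~(H2).
The variable $d\sum_e\xi(e)w_e(f)$ has mean zero, and the height of $x$ changes it by $O(\sum_{e\ni x}m_e(f))$.
So (C2) gives the second part.

Choose $\gamma$ so small that every vertex is low or high with probability at most~$\beta$.
Then (H3) follows from (C3) and~(R1).
Finally, $W_e$ avoids $V(R)$ with probability at least $1-\eps$, and its vertices are distinct.
The probability in~(H4) is therefore a function of the heights with mean $\Omega(\gamma^{L+1})$.
The height of $x$ changes it by at most $\Pr(x\in W_e)$, so (C2) applies again.
\end{proof}

\begin{lemma}
\label{lem:cuts}
If $g\colon V(\Gamma')\to\{0,1\}$ cuts $c$ edges of~$H$, then $g$ has a $\{0,1\}$-valued extension to $V(\Gamma)$ with $\cut(g)=O(c)$.
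\end{lemma}

\begin{proof}
Let $U$ consist of both nodes of every vertex of~$R$, the nodes $u^+$ with $u$ high, and the nodes $v^-$ with $v$ low.
Let $e=uv$ be a cut edge of $\Gamma-U$.
Whenever $W_e$ alternates as in~(H4), the walk $u^+x_0^-x_1^+\cdots x_k^+v^-$ lies in~$H$, so it contains a cut edge of~$H$.
Writing $c(p)$ for the number of cut edges of $H$ at~$p$, we obtain
\[
\gamma'\le\frac{c(u^+)+c(v^-)}d+\sum_{f\in H\text{ cut}}m_e(f).
\]
Summing over $e$ and using~(D3) shows that $\Gamma-U$ has at most $(2+L)c/\gamma'$ cut edges.
By (H3) and Lemma~\ref{lem:extend}, there is a function $\tilde g$ on $V(\Gamma)$ that agrees with $g$ outside~$U$ and has $\cut(\tilde g)=O(c)$.

Let $D\subseteq U$ be the set of nodes of $\Gamma'$ where $g$ and $\tilde g$ differ.
An edge of $H$ with exactly one end in~$D$ is cut by $g$ or by~$\tilde g$, so there are $O(c)$ such edges.
Call the nodes $a^-$ with $a\in A$ and $b^+$ with $b\in B$ \emph{ports}.
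Every port has at least $d/2$ neighbors in~$H$ outside~$U$, so $D$ contains $O(c/d)$ ports.
By~(R2), every other node of $D$ is joined in $H$ to at least $d/(2K)$ ports.
Each of these edges has exactly one end in $D$ or ends in a port in~$D$, so there are $O(c)$ of them in total.
Hence $|D|=O(c/d)$.
Extending $g$ by the values of $\tilde g$ on~$X$ gives $\cut(g)\le\cut(\tilde g)+d|D|=O(c)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We show that $H$ has a perfect matching.
By Lemma~\ref{lem:frac}, its two sides have the same size.
Let $S$ be a set of positive nodes of~$H$, and let $g$ be the indicator function of $S\cup N_H(S)$.
Let $c$ be the number of edges of $H$ cut by~$g$, and extend $g$ by Lemma~\ref{lem:cuts}.
As the weights $y$ sum to~1 at every node,
\begin{equation}
\label{eq:hall}
|S|-|N_H(S)|=\sum_{e\in\Gamma'}y(e)\nabla g(e)=\sum_{e\in H}z(e)\nabla g(e)+\sum_e\xi(e)\nabla g(e).
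\end{equation}
Every cut edge $e$ of $H$ has $\nabla g(e)=-1$.
So by~(H1), the first sum on the right is at most $-\Omega(c/d)$.
In the second sum we write $g=(g-Pg)+Pg$ and use~\eqref{eq:tele}, which gives
\[
\sum_e\xi(e)\nabla g(e)=\sum_p\sigma(p)\big(g(p)-Pg(p)\big)\sum_{e\ni p}\xi(e)+\sum_f\nabla g(f)\sum_e\xi(e)w_e(f).
\]
We have $\sum_p|g(p)-Pg(p)|=2\cut(g)/d$.
By~(H2), this expression is therefore at most $o(1/d)\cut(g)=o(1/d)\,c$ in absolute value.
For large~$d$ it follows that \eqref{eq:hall} is not positive, so Hall's condition holds.

A perfect matching of $H$ extends $R$ to a spanning union of disjoint directed cycles.
Heights increase strictly along the arcs of~$H$, so each of these cycles contains an arc of~$R$.
By~(R4), there is a Hamilton path from $s$ to~$t$.
Choosing $s$ and $t$ adjacent gives a Hamilton cycle.
\qed

\section{Simple polytopes}
\label{sec:poly}

\subsection{Preliminaries}

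Let $\Delta$ be a simplicial sphere whose facets have $d$ elements.
A \emph{ridge} is a face with $d-1$ elements.
The \emph{flip graph} of $\Delta$ has the facets as its vertices, and two facets are adjacent if they share a ridge.
This graph is connected and $d$-regular.
A \emph{missing face} is an inclusion-minimal non-face, and $\Delta$ is \emph{flag} if all missing faces have two elements.

For a face $\alpha$, let $[\alpha]$ be the subgraph of the flip graph induced by the facets that contain~$\alpha$.
If $|\alpha|=d-2$, then $[\alpha]$ is a cycle.
If $|\alpha|=d-3$, then $[\alpha]$ is dual to a triangulated 2-sphere, so it is cubic and 3-connected.
When $\Delta$ is dual to a simple $d$-polytope, the flip graph is the graph of the polytope, and these cubic graphs are the graphs of its 3-faces.

\begin{theorem}
\label{thm:sphere}
For every $M$ there is a $d_0$ such that the following holds for all $d\ge d_0$.
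Let $\Delta$ be a simplicial sphere whose facets have $d$ elements, and suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
\item every face with $d-3$ elements lies in at most $M$ facets, and
\item every missing face has at most $(1-1/M)d$ elements.
\end{enumerate}
Then the flip graph of $\Delta$ has a Hamilton cycle.
Moreover, any two distinct facets that are joined by a walk of odd length are the ends of a Hamilton path.
\end{theorem}

\begin{corollary}
For every $M$, all flag simple polytopes of sufficiently large dimension whose 3-faces have at most $M$ vertices are Hamiltonian.
\end{corollary}

For example, suppose that all edges of a polytope are parallel to roots of a crystallographic root system.
Then the normal fan of each 3-face coarsens a Weyl arrangement of rank~3, so we can take $M=48$.
The corollary thus covers all flag simple generalized permutahedra of large dimension, for all Weyl groups.

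\subsection{Proof of Theorem~\ref{thm:sphere}}

We construct a detour system, with implicit constants that depend only on~$M$.
We use three elementary facts.
\begin{enumerate}[label=(F\arabic*)]
\item In a 2-connected non-bipartite graph, any two distinct vertices are joined by a path of odd length.
\item If deleting a vertex from a cubic graph leaves a properly 2-colored graph, then its three neighbors have the same color.
\item If deleting an edge from a cubic graph leaves a properly 2-colored graph, then its two ends have different colors.
\end{enumerate}
For (F1), join the two vertices to an odd cycle by disjoint paths.
For (F2) and~(F3), compare the degree sums of the two color classes modulo~3.
By (F1) and~(F3), the ends of any edge in a 3-connected cubic graph are joined by an odd path that avoids this edge.

Fix an arc $uv$ of the flip graph, and let $\rho:=u\cap v$.
For $i\in\rho$, let $u_i$ and $v_i$ be the neighbors of $u$ and $v$, respectively, that do not contain~$i$.

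\subsubsection*{Step 1: An odd path}

Choose distinct $i,j,k\in\rho$ uniformly at random, and put
\[
\Phi:=[\rho\setminus\{i,j\}],\qquad\Psi_u:=[u\setminus\{i,j,k\}],\qquad\Psi_v:=[v\setminus\{i,j,k\}].
\]
Let $J$ be the union of these three graphs with $u$ and $v$ deleted.
We claim that $J$ contains an odd path from $u_i$ to~$v_j$.
These two vertices are distinct, as only $u_i$ contains~$j$.

We first show that $J-x$ is connected for every vertex~$x$.
Each of the three graphs contains $u$ or~$v$ and stays connected when $x$ is deleted.
So every vertex of $J-x$ is connected in $J-x$ to one of $u_i,u_j,u_k,v_i,v_j,v_k$.
The first three of these lie in~$\Psi_u$, which does not contain~$v$, and the last three lie in~$\Psi_v$, which does not contain~$u$.
Both $\Psi_u-u-x$ and $\Psi_v-v-x$ are connected.
They are joined by one of the two disjoint paths $[\rho\setminus\{i\}]-u-v$ and $[\rho\setminus\{j\}]-u-v$.
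Hence $J$ is 2-connected.

If $J$ is not bipartite, the claim follows from~(F1).
Otherwise, 2-color~$J$ properly.
By~(F2), the vertices $u_i,u_j,u_k$ have the same color, and we give $u$ the other color.
We color $v$ in the same way.
Then $\Phi$ without the edge $uv$ is properly colored, so $u$ and $v$ have different colors by~(F3).
Hence $u_i$ and $v_j$ have different colors, and the claim follows.

Fix such a path~$W$.
It has at most $3M$ vertices.

\subsubsection*{Step 2: Spreading the edges}

Call an edge of $W$ \emph{critical} if its ridge omits exactly one element of~$\rho$.
Such a ridge has the form $(\rho\setminus\{x\})\cup\{p\}$ with $x\in\{i,j,k\}$ and $p\notin\rho$.
The set $\rho\cup\{p\}$ is not a face, since otherwise it would be $u$ or $v$ and lie on~$W$.
So it contains a missing face~$\tau$, and $p\in\tau$.
By~(ii), we have $|\rho\setminus\tau|=d-|\tau|\ge d/M$.

We process the critical edges one after the other.
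Choose distinct $a,b\in\rho\setminus\tau$ uniformly among the elements that were not chosen before, in this step or in Step~1.
Replace the critical edge by an odd path between its ends that avoids this edge and lies in the cubic graph $[(\rho\setminus\{x,a,b\})\cup\{p\}]$.
All vertices of the current path contain $a$ and~$b$, so it meets this cubic graph only in the ends of the critical edge.
The result is therefore again an odd path.
It avoids $u$ and~$v$, as they do not contain~$p$.

The ridge of every new edge omits at least two elements of~$\rho$.
Indeed, it contains $p$ and can omit only $x,a,b$.
Omitting only $x$ would give the critical edge itself, and omitting only $a$ or only $b$ would give a set that contains~$\tau$.

Let $W'$ be the final path.
Its ends are uniform in $N(u)\setminus\{v\}$ and in $N(v)\setminus\{u\}$.
With probability $1-1/d$ we put $W_{uv}:=W'$.
With probability $1/d$ we let $W_{uv}$ start at~$v$, traverse $W'$ backwards, and end at~$u$.
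Then $W_{uv}$ is an odd path of length $O(1)$, and (D1) holds.

\subsubsection*{Step 3: Verifying \textup{(D2)} and \textup{(D3)}}

We chose $O(1)$ elements of~$\rho$, and each choice takes any given value with conditional probability $O(1/d)$.
Every vertex and every ridge on $W'$ contains all elements of $\rho$ that were not chosen.
Every vertex of $W'$ omits at least one element of~$\rho$, and every ridge on $W'$ omits at least two.
So $W'$ contains a given vertex with probability $O(d^{-1})$ and a given edge with probability $O(d^{-2})$.
The same bounds hold for $u$, $v$ and the edges at these vertices in~$W_{uv}$.
This proves~(D2).

For~(D3), fix an edge~$f$.
It lies in $O(d^2)$ graphs $[\alpha]$ with $|\alpha|=d-3$.
By~(i), each of them can occur as $\Phi$ for $O(1)$ arcs~$uv$, each time with probability $O(d^{-2})$.
It can occur as $\Psi_u$ or $\Psi_v$ for $O(d)$ arcs, each time with probability $O(d^{-3})$.
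So the probabilities that $f$ lies on $W$ sum to $O(1)$ over all arcs~$uv$.

In Step~2, the edge $f$ can only appear when an edge in one of these $O(d^2)$ graphs is replaced.
Each graph has $O(1)$ edges, and we just showed that each edge lies on $W$ with total probability $O(1)$.
When an edge is replaced, a given graph is selected with probability $O(d^{-2})$.
So Step~2 also contributes $O(1)$.
Finally, $f$ is incident with $u$ or $v$ for $O(d)$ arcs~$uv$, which contributes $O(1/d)$.

We have found an $L$-detour system with $L$ depending only on~$M$, so Theorem~\ref{thm:main} applies.
\qed

\section{Gray codes for geometric objects}
\label{sec:geo}

To check condition~(i) of Theorem~\ref{thm:sphere}, it suffices to bound the number of elements that can be added to a face with $d-3$ elements.

\subsection{Pseudo-triangulations}

Let $S$ be a set of $n$ points in the plane with no three on a line.
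A \emph{pseudo-triangle} is a simple polygon with exactly three convex vertices, its \emph{corners}, which are joined by three concave \emph{chains}.
A \emph{pseudo-triangulation} of~$S$ is a subdivision of its convex hull into pseudo-triangles with vertex set~$S$.
A vertex of a plane straight-line graph is \emph{pointed} if it is incident with an angle larger than~$\pi$.
A pseudo-triangulation is pointed if all its vertices are.

\begin{theorem}
\label{thm:pseudo}
There is an $n_0$ such that the following holds for every set $S$ of $n\ge n_0$ points in general position.
The pseudo-triangulations of~$S$ can be listed cyclically so that each step removes, inserts or exchanges one edge.
The pointed pseudo-triangulations of $S$ can be listed cyclically so that each step exchanges one edge.
\end{theorem}

\begin{proof}
Let $m$ be the number of interior points of~$S$.
Consider the complex $\Delta$ whose elements are the segments spanned by $S$ other than the hull edges, together with one \emph{mark} for each interior point.
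A set of elements is a face if its segments do not cross and all marked points are pointed.
Orden and Santos~\cite{OS} proved that $\Delta$ is dual to a simple polytope of dimension $d=n+2m-3$.
Its facets are the pseudo-triangulations with all pointed interior points marked, and adjacent facets differ by removing, inserting or exchanging one edge.

A missing face consists of two crossing segments, or of a mark and three segments at the marked point that do not lie in a half-plane.
So condition~(ii) of Theorem~\ref{thm:sphere} holds.

To verify~(i), let $\alpha$ be obtained from a facet $T$ by deleting three elements.
Call a point \emph{special} if it is an end of a deleted segment or its mark was deleted.
Call a pseudo-triangle of $T$ \emph{affected} if it is incident with a deleted segment, or contains the reflex angle at a point whose mark was deleted.
There are at most six special points and at most six affected pseudo-triangles.
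Only marks of special points can be added to~$\alpha$.

Now let $xy\notin T$ be a segment that can be added to~$\alpha$.
Suppose that it enters an unaffected pseudo-triangle.
Then it stays inside it, and all reflex vertices of this pseudo-triangle are marked in~$\alpha$.
So the segment could also be added to~$T$, which is impossible.
Therefore each of its ends is a special point, or a corner of an affected pseudo-triangle, or a non-special inner vertex of one of the at most 18 chains of these pseudo-triangles.
In the last case the end is marked and must stay pointed, so the line $xy$ is tangent to the chain there.

The first two cases concern at most 24 points, and each of them lies on at most two such tangents to any chain.
A segment that is tangent to the same chain at both ends is an edge of~$T$.
For two different chains, consider the two subpaths formed by their inner vertices.
These are disjoint convex arcs, since every point has at most one reflex angle.
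The convex hull of each arc is bounded by the arc and one more segment.
So the boundaries of the two hulls cross at most four times, and the hulls have at most six common tangents.
Altogether, the number of elements that can be added to $\alpha$ is bounded by an absolute constant, and Theorem~\ref{thm:sphere} applies.

The pointed pseudo-triangulations are the facets of the link in $\Delta$ of the set of all marks; this sphere is dual to the polytope of Rote, Santos and Streinu~\cite{RSS}.
Its facets have $n+m-3$ elements.
It inherits the bound in~(i), and its missing faces have at most three elements.
So Theorem~\ref{thm:sphere} applies again.
\end{proof}

\subsection{Multitriangulations}

A \emph{$k$-triangulation} of a convex $n$-gon is a maximal set of diagonals in which no $k+1$ cross pairwise.
A flip exchanges one diagonal for another.
For $k=1$ the flip graph is the graph of the associahedron, one of the classical examples in~\cite{HHMW}.

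\begin{theorem}
\label{thm:multi}
For all but finitely many pairs $(n,k)$ with $k\ge1$ and $n\ge2k+2$, the flip graph of $k$-triangulations of a convex $n$-gon has a Hamilton cycle.
\end{theorem}

\begin{proof}
Disregard the diagonals that belong to all $k$-triangulations.
The $k$-triangulations are then the facets of a simplicial sphere, and they have $d=k(n-2k-1)$ elements; see~\cite{Stu}.
The missing faces are the sets of $k+1$ pairwise crossing diagonals.
If $n=2k+2$, then the flip graph is the complete graph on $k+1$ vertices.
Otherwise $k+1\le d/2+1$, so condition~(ii) holds for large~$d$.

Pilaud and Pocchiola~\cite{PP} identify $k$-triangulations with the pseudoline arrangements that have a certain fixed support.
Diagonals correspond to contact points, and any two pseudolines cross exactly once.
A flip exchanges a contact point of two pseudolines with their crossing point, by swapping the parts of these two pseudolines between the two points.

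Delete three contact points from a facet.
They involve at most six pseudolines.
Consider the set formed by these three points and the at most 15 crossing points among these pseudolines.
Flipping one of the three points preserves this set, as well as the union of these pseudolines.
All facets that contain the remaining contact points are reached by repeating such flips.
So at most 18 elements can be added to a face with $d-3$ elements, which proves~(i).
As only finitely many pairs $(n,k)$ have $d<d_0$, the claim follows from Theorem~\ref{thm:sphere}.
\end{proof}

\section{Limitations of our approach}
\label{sec:limits}

The bound $m_e(f)\le d^{-1-1/L}$ in~(D2) cannot be relaxed to $m_e(f)\le L/d$.
To see this, let $d$ be divisible by~3, and follow Meredith's construction~\cite{Mer}.
Replace each vertex of the Petersen graph by a copy of $K_{d,d-1}$, and each edge by a matching of size $d/3$ between the larger sides, so that the resulting graph is $d$-regular.
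Random paths of length 1 or~3 satisfy (D1), (D3) and the relaxed form of~(D2).
However, a Hamilton cycle would pass through every copy of $K_{d,d-1}$ exactly once, and so it would give a Hamilton cycle of the Petersen graph.

Theorem~\ref{thm:sphere} does not settle Barnette's conjecture in full.
It says nothing about small dimensions, in particular about $d=4$, and we made no attempt to optimize~$d_0$.
Condition~(i) keeps the detours short.
Condition~(ii) excludes, for instance, a polytope with a truncated vertex, whose graph has a nontrivial cut with only $d$ edges and hence has no detour system.
It would be interesting to remove~(ii), as the theorem would then cover all simple generalized permutahedra and all non-degenerate transportation polytopes of large dimension.

Finally, our criterion requires a regular graph, and it proves only the existence of a Gray code.
The zigzag framework also handles irregular flip graphs, and it produces its listings by a simple greedy rule.
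We do not know whether the Gray codes of Section~\ref{sec:geo} can be computed with polynomial delay and polynomial memory.

\end{document}
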